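\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmq}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\m}[1]{\mathbb{#1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\def\bq{\begin{quotation}}
\def\eq{\end{quotation}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}:}

\begin{document}

\title[Rigidity in $p$-adic Lie groups]
{Which rigidity theorems hold in all $p$-adic Lie groups?}
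\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Benoist--Quint classification of stationary measures
holds in every $S$-adic Lie group, with no regularity assumption, and we
deduce that compact orbit closures are homogeneous. We also show that
Ratner's theorems on one-parameter subgroups are false in this generality.
\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

\subsection{Motivations}

Let $G$ be an $S$-adic Lie group, i.e. a group which is locally a finite
product of real and $p$-adic Lie groups. Let $\La$ be a discrete subgroup
and $X=G/\La$. Two theorems force a probability measure on $X$ to be
homogeneous. The theorem of Ratner applies to the ergodic measures of
$\Ad$-unipotent one-parameter subgroups. The theorem of Benoist and Quint
applies to the ergodic stationary measures of random walks whose adjoint
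Zariski closure is semisimple with no compact factor.

Both theorems hold in every real Lie group. With $p$-adic factors, they
have been proved only when $G$ is close enough to an algebraic group.
Margulis and Tomanov \cite{MaTo} proved the first one for algebraic groups.
Ratner \cite{Ra} proved it for {\it regular} groups, those in which the
kernel of $\Ad$ is central and the finite subgroups have bounded order.

A $p$-adic Lie group is {\it weakly regular} if its one-parameter
morphisms are determined by their derivative. Benoist and Quint showed in
\cite{BQ21} that such a group has a regular open subgroup containing all
its one-parameter subgroups. This carries Ratner's theorem over to weakly
regular groups, and these groups are the setting of their own theorems in
\cite{BQII} and \cite{BQIII}.

Many groups are left out, for instance the amalgams of
\cite[Ex. 5.14]{BQ21} and groups of piecewise affine maps of $\m Z_p^d$.
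Our purpose is to decide whether the regularity assumptions are needed.
The answer is not the same for the two theorems.

\subsection{Main results}

Let $\mu$ be a compactly supported probability measure on $G$ and
$\Ga_\mu$ the closed subgroup spanned by its support. Assume that the
Zariski closure of $\Ad(\Ga_\mu)$ is connected and semisimple with no
compact factor, in the sense of Definition \ref{deftype}.
We will prove (Theorem \ref{thstat}):
\bq
{\it For every $S$-adic Lie group $G$, every $\mu$-ergodic
$\mu$-stationary probability measure on $G/\La$ is $\Ga_\mu$-invariant and
homogeneous.}
\eq
We will deduce from it (Theorem \ref{thorbit}):
\bq
{\it Every compact $\Ga_\mu$-orbit closure in $G/\La$ is homogeneous, and
the random walk equidistributes on average in it.}
\eq
This covers all the orbits when $\La$ is a lattice in a $p$-adic Lie group,
since such a lattice is cocompact. Unbounded orbits, which may occur for
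lattices when $G$ has a real factor, are not studied here.
In the opposite direction, we will prove (Theorem \ref{thratner}):
\bq
{\it There exist a compactly generated $p$-adic Lie group $G$, a lattice
$\La$ and a one-parameter subgroup which has on $G/\La$ a non-homogeneous
orbit closure and a non-homogeneous ergodic probability measure.}
\eq

The proof in \cite{BQII} constructs measures which are invariant under
one-parameter subgroups and applies Ratner's theorem to them. By Theorem
\ref{thratner}, that step is not available in general. Our proof uses
neither Ratner's theorem nor any case of the theorem of Benoist and Quint,
and it treats the real and $p$-adic places together. It has three
ingredients.

The first one is to prove the invariance of the stationary measure {\it
before} classifying it. We show that its Furstenberg entropy vanishes, by
combining the submodularity of entropy with an argument in the style of
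Harder and Narasimhan. Submodular inequalities between anisotropic scales
were used for random walks on homogeneous spaces by B\'enard and He
\cite{BH}.

The second one is a form of the exponential drift of \cite{BQI} and
\cite{BQII}. Since the measure is now invariant, we may replace $\mu$ by a
random walk of Schottky type. A weight with exponential tails then takes
the place of the local limit theorem. As in Einsiedler's treatment
\cite{Ei} of ${\rm SL}(2,\m R)$-invariant measures, the drift is run in an
invariant complement to the Lie algebra of the stabilizer.

The drift produces directions of invariance which depend on the point of
$X$. The third ingredient removes this dependence. It is a holonomy
argument, close to the invariance principle of Ledrappier \cite{Le} and to
arguments in \cite{EsMi} and \cite{EsLi}. For real Lie groups, Eskin and
Lindenstrauss \cite{EsLi} allow more general supports and Zariski closures
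than we do.

\subsection{Plan}

Chapter \ref{secprel} collects definitions and classical facts.
In Chapter \ref{secinv} we show that stationary measures are invariant.
In Chapter \ref{secschottky} we construct the auxiliary random walk, and in
Chapter \ref{secdrift} we use it to find new directions of invariance.
The three theorems above are proved in Chapter \ref{sechom}. The last of
them, in Section \ref{secexample}, can be read independently.

\section{Preliminary results}
\label{secprel}

\bq
We fix the notation and state the facts that will be taken for granted.
\eq

\subsection{$S$-adic Lie groups}

Let $S$ be a finite set of primes, which may also contain $\infty$, and let
$\m Q_\infty=\m R$. An {\it $S$-adic Lie group} is a second countable locally
compact group $G$ which is locally isomorphic to a product of $p$-adic Lie
groups, $p\in S$. Its Lie algebra is $\g g=\bigoplus_p\g g_p$. A {\it
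subspace} of $\g g$ is a sum of $\m Q_p$-subspaces of the $\g g_p$, and its
dimension is the sum of their dimensions. We write $gv$ for $\Ad(g)v$.

The map $\exp$ is a homeomorphism from a neighborhood of $0$ onto a
neighborhood of $e$, and in this chart the product is given by the
Baker--Campbell--Hausdorff series. We will use two more facts (see
\cite[Prop. 1.5]{Ra}, \cite[\S5]{BQII} and \cite[Lem. 4.2]{BQ21}).
First, a closed subgroup $L$ is an $S$-adic Lie group: there is a
subalgebra $\g l$ such that, for $v$ small, $\exp v\in L$ if and only if
$v\in\g l$. Second, for every compact set $Q\subset G$, there is $\eps>0$
such that
\begin{equation}
\label{eqlocal}
g\exp(v)g^{-1}=\exp(gv)\quad\text{for $g\in Q$ and $\|v\|\leq\eps$.}
\end{equation}
For a long product $g$ of elements of $Q$, this identity may fail even when
$v$ and $gv$ are both small. It does hold when all the intermediate vectors
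are small.

Throughout the text $\La$ is a discrete subgroup of $G$ and $X=G/\La$.
A probability measure $\nu$ on $X$ is {\it $\mu$-stationary} if
$\mu*\nu=\nu$, and {\it $\mu$-ergodic} if it is extremal among such
measures. It is {\it homogeneous} if its stabilizer $L$ in $G$ is
transitive on its support; this support is then also called homogeneous.
It is enough that $\nu$ be carried by one $L$-orbit. Indeed such an orbit
is closed, since otherwise it would contain infinitely many disjoint pieces
of the same positive mass near a point of its boundary.

\subsection{Semisimple Zariski closures}

\begin{Def}
\label{deftype}
A subgroup $\Ga$ of $G$ is of noncompact semisimple type if, for all $p$
in $S$, the Zariski closure $H_p$ of $\Ad_{\g g_p}(\Ga)$ is Zariski
connected and semisimple, and $\Ga$ is unbounded in every nontrivial
irreducible representation of $H_p$ over $\m Q_p$.
\end{Def}

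The last condition means that $\Ga$ is unbounded in each simple factor of
$H_p$. The group $H_p$ may be trivial. For such a group $\Ga$ we write
\begin{equation}
\label{eqdecomp}
\g g=\g c\oplus\bigoplus_{i\in I}V_i,\qquad v=v_{\g c}+\sum_{i\in I}v_i,
\end{equation}
where $\g c$ is the space of fixed vectors and each $V_i$ is a nontrivial
irreducible subspace of some $\g g_p$. On $V_i$ the group $\Ga$ is
unbounded, has determinant one, and is strongly irreducible: it preserves
no finite union of nonzero proper subspaces. We give $V_i$ a Euclidean
norm if $p=\infty$ and a maximum norm otherwise, and we set
$\|v\|=\max(\|v_{\g c}\|,\max_i\|v_i\|)$. The norm of $g$ on $V_i$ is denoted
by $\|g\|_i$. One has $\|g\|_i\geq1$ for $g\in\Ga$.

\begin{Lem}
\label{lemzariski}
Let $\Ga$ be of noncompact semisimple type.\\
$a)$ Given nonempty Zariski open sets $O_p\subset H_p$, some element of
$\Ga$ has its image in $O_p$ for all $p$.\\
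$b)$ A $\Ga$-invariant probability measure on a Grassmannian of $\g g_p$ is
carried by the $\Ga$-invariant subspaces.
\end{Lem}

\begin{proof}
$a)$ Embed all the fields $\m Q_p$ in $\m C$. The identity component of the
Zariski closure of $\Ga$ in $\prod H_p(\m C)$ is irreducible and maps onto
each factor.

$b)$ View the measure on $\m P(\wedge^k\g g_p)$. If it is not carried by the
fixed lines, an equivariant projection yields a nonzero finite invariant
measure on $\m P(V)$, for some nontrivial irreducible summand $V$. By
Furstenberg's lemma, an unbounded subgroup of ${\rm SL}(V)$ which preserves
such a measure is not strongly irreducible. This is a contradiction.
\end{proof}

\subsection{Leafwise measures}
\label{secleaf}

Let a nilpotent $S$-adic Lie group $N$ act continuously on $X$ with
discrete stabilizers, and let $\nu$ be a probability measure on $X$. The
{\it leafwise measures} $m_x$ of $\nu$ are Radon measures on $N$, defined up
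to a scalar for almost all $x$, which describe $\nu$ along the orbits
through the maps $n\mapsto nx$. They are natural with respect to
isomorphisms, and have the following properties (see \cite[\S4.1]{BQI} and
\cite[\S6]{EiLi}). We denote by $m\cdot n$ the right translate of $m$.
\begin{itemize}
\item[(L1)] There is a conull set on which $e\in\supp m_x$, and such that
$m_x$ is proportional to $m_{nx}\cdot n$ whenever $x$ and $nx$ belong to it.
\item[(L2)] If $X'$ is conull then, for almost all $x$, one has $nx\in X'$
for $m_x$-almost all $n$.
\item[(L3)] If almost all $m_x$ are left invariant under a subgroup $U$,
then $\nu$ is $U$-invariant.
\end{itemize}
They are constructed by disintegration in flow boxes. For a continuous
family of actions, this construction gives measures and conull sets which
depend measurably on the parameter.

\begin{Lem}
\label{lemright}
If almost all $m_x$ are right invariant under the same subgroup $U$, then
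$\nu$ is $U$-invariant.
\end{Lem}

\begin{proof}
By (L1) and (L2), $m_x$ is right invariant under $n^{-1}Un$ for
$m_x$-almost all $n$, hence for all $n$ in its support. Let $U'$ be the
closed subgroup spanned by these conjugates. It is unimodular, and $m_x$ is
an integral of Haar measures on cosets $nU'$ with $n\in\supp m_x$. Each of
these measures is left $U$-invariant, so that (L3) applies.
\end{proof}

\section{Invariance of stationary measures}
\label{secinv}

\bq
This chapter reduces the study of stationary measures to that of invariant
measures.
\eq

\begin{Prop}
\label{proinv}
Let $\mu$ be a compactly supported probability measure on $G$ with
$\Ga_\mu$ of noncompact semisimple type. Every $\mu$-stationary probability
measure $\nu$ on $X$ is $\Ga_\mu$-invariant.
\end{Prop}

\subsection{The mass of small bodies}

\bq
We attach to $\nu$ a function on the set of shapes of neighborhoods.
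\eq

A {\it body} is a product $D=\prod D_p\subset\g g$, where $D_\infty$ is a
compact convex symmetric neighborhood of $0$ and the other $D_p$ are
compact open subgroups. For $t>0$, the body $tD$ is obtained by dilating
the real factor only. Let $s$ be the map which multiplies $\g g_\infty$ by
$1/2$ and the other $\g g_p$ by $p$. For $n$ large, we set
$D[n]:=\exp(s^nD)$. This set is symmetric. Given bodies $D$, $D'$ and a
compact set $Q\subset G$, one has, for $n$ large and $g\in Q$,
\begin{equation}
\label{eqbch}
D[n]\,D'[n]\subset(2D+2D')[n],\qquad g^{-1}D[n]\,g=(g^{-1}D)[n].
\end{equation}
In this chapter the constants $C$ and $O(1)$ do not depend on the bodies,
but the meaning of ``$n$ large'' does.

\begin{Lem}
\label{lemcover}
Let $D\subset D'$ be bodies. For $n$ large and for all finite measures
$\nu_1$, $\nu_2$ on $X$, one has
$$
\int_X\frac{\nu_1(D'[n]x)}{\nu_2(D[n]x)}\,d\nu_2(x)\leq
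C\,\frac{\vol D'}{\vol D}\,\nu_1(X).
$$
\end{Lem}

\begin{proof}
Choose a maximal family of $g_j\in D'[n]$ such that the sets
$(\frac1{16}D)[n]g_j$ are disjoint. These sets lie in $(4D')[n]$. Comparing
Haar measures, there are at most $C\vol D'/\vol D$ of them. By maximality,
the sets $(\frac14D)[n]g_j$ cover $D'[n]$. By Fubini's theorem our integral
is
$$
\int_X\int_{D'[n]y}\frac{d\nu_2(x)}{\nu_2(D[n]x)}\,d\nu_1(y).
$$
The set $(\frac14D)[n]g_jy$ is contained in $D[n]x$ for each of its points
$x$. Hence it contributes at most $1$ to the inner integral.
\end{proof}

Fix a body $D_0$ and set
$$
\Phi_n(D):=\int_X\log\frac{\nu(D[n]x)}{\nu(D_0[n]x)}\,d\nu(x).
$$
By Lemma \ref{lemcover} with $D'=D+D_0$, this ratio and its inverse have
bounded integrals as $n\to\infty$. Hence the logarithms are uniformly
integrable. Let $\Phi(D)$ be the limit of $\Phi_n(D)$ along a fixed free
ultrafilter.

\begin{Lem}
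\label{lemsuper}
For all bodies $D$, $D'$, one has
\begin{gather}
\label{eqlip}
0\leq\Phi(D')-\Phi(D)\leq\log\frac{\vol D'}{\vol D}+C
\quad\text{if $D\subset D'$},\\
\label{eqsuper}
\Phi(D)+\Phi(D')\leq\Phi(D\cap D')+\Phi(D+D')+C.
\end{gather}
\end{Lem}

\begin{proof}
Lemma \ref{lemcover} and Jensen's inequality give \eqref{eqlip}.
Set $D^-=4(D\cap D')$ and $D^+=2(D+D')$, and let $X_0\subset X$ be compact.
We claim that, for $n$ large,
$$
\int_{X_0}\frac{\nu(D[n]x)\;\nu(D'[n]x)}
{\nu(D^-[n]x)\;\nu((3D^+)[n]x)}\,d\nu(x)\leq1.
$$
Write the numerator as an integral over $y\in D[n]x$ and $z\in D'[n]x$. For
such points one has $z\in D^+[n]y\subset(3D^+)[n]x$. Fix $y$ and $z$. Two
points $x$, $x'$ of $X_0\cap D[n]y\cap D'[n]z$ satisfy
$x'\in(4D)[n]x\cap(4D')[n]x$. Since $\La$ is discrete, this intersection is
$D^-[n]x$ for $n$ large. Hence the integral of $1/\nu(D^-[n]x)$ over these
points $x$ is at most $1$. There remains the integral of $1/\nu(D^+[n]y)$
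over the pairs with $z\in D^+[n]y$, which is $1$. This proves the claim.

The logarithm of the integrand therefore has integral at most $1$ on $X_0$.
By uniform integrability, its integral on $X\smallsetminus X_0$ is also at
most $1$ when $X_0$ is large. With \eqref{eqlip}, this gives
\eqref{eqsuper}.
\end{proof}

\begin{Rmq}
\label{rmqriemann}
We will integrate $\Phi(g^{-1}D)$ against compactly supported probability
measures. When $g$ varies in a small open set, the bodies $g^{-1}D$ stay
between two bodies $D'$ and $2D'$. By \eqref{eqlip}, the integrand is thus
within $O(1)$ of a Borel function with finitely many values, and the
integral, read as an upper integral, is within $O(1)$ of a finite Riemann
sum. Up to $O(1)$, it commutes with limits along ultrafilters and with
invariant means.
\end{Rmq}

\subsection{Furstenberg entropy}

\bq
The function $\Phi$ records the defect of invariance of $\nu$.
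\eq

The relative entropy of a probability measure $\nu_1$ is given by the
Donsker--Varadhan formula
$$
H(\nu_1|\nu)=\sup_f\Big(\int f\,d\nu_1-\log\int e^f\,d\nu\Big).
$$
The supremum is the same over continuous functions with compact support
and over all measurable functions for which the expression is defined. Set
$h_k:=\int H(g_*\nu|\nu)\,d\mu^{*k}(g)$. The number $h:=h_1\in[0,\infty]$ is
the {\it Furstenberg entropy} of $\nu$, see \cite{Fu}. It is zero only if
$\nu$ is $\Ga_\mu$-invariant. When it is finite, the chain rule for
Radon--Nikodym derivatives and stationarity give $h_k=kh$.

\begin{Lem}
\label{lementropy}
The entropy $h$ is finite and, for all bodies $D$ and all $k\geq1$,
\begin{equation}
\label{eqharm}
\Big|\int\Phi(g^{-1}D)\,d\mu^{*k}(g)-\Phi(D)-kh\Big|\leq C .
\end{equation}
\end{Lem}

\begin{proof}
For $g\in\supp\mu^{*k}$, the measure $\nu_1=g_*\nu$ is carried by
$\supp\nu$. Set
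$$
\psi_n(y):=\frac{\nu_1(D[n]y)}{\nu(D[n]y)},\qquad
J_n(g):=\int\log\psi_n\,d\nu_1 .
$$
By Lemma \ref{lemcover}, one has $\int\psi_n\,d\nu\leq C$ and
$\int\psi_n^{-1}d\nu_1\leq C$. Hence
$$
-\log C\leq J_n(g)\leq H(\nu_1|\nu)+\log C .
$$
Let $f$ be continuous with compact support. Jensen's inequality, the
uniform continuity of $f$, and Lemma \ref{lemcover} for the measures
$e^f\nu$ and $\nu_1$ give
$$
\int f\,d\nu_1-J_n(g)\leq\log\int e^f\psi_n^{-1}d\nu_1
\leq\log\Big(C\int e^fd\nu\Big)+o(1).
$$
Thus $\liminf J_n(g)\geq H(\nu_1|\nu)-\log C$. By Fatou's lemma, all the
limit points of $\int J_n\,d\mu^{*k}$ lie within $\log C$ of $h_k$.

Now set $\varphi(x)=\log\nu(D[n]x)$. By \eqref{eqbch},
$$
\log\psi_n(gx)=\log\frac{\nu((g^{-1}D)[n]x)}{\nu(D[n]x)}
+\varphi(x)-\varphi(gx).
$$
For the measure $\mu^{*k}\otimes\nu$, the negative part of the left side
and the first term on the right are integrable. Since $x$ and $gx$ have the
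same law, truncating $\varphi$ shows that the positive and negative parts
of $\varphi(x)-\varphi(gx)$ have the same integral. Therefore
$$
\int J_n\,d\mu^{*k}=\int\Phi_n(g^{-1}D)\,d\mu^{*k}(g)-\Phi_n(D).
$$
This is bounded in $n$, so that $h_k$ is finite, and \eqref{eqharm}
follows.
\end{proof}

\subsection{Vanishing of the entropy}

\bq
We show that \eqref{eqlip}, \eqref{eqsuper} and \eqref{eqharm} are
incompatible with $h>0$.
\eq

\begin{proof}[Proof of Proposition \ref{proinv}]
Write $\g g=W_1\oplus\cdots\oplus W_r$, where the $W_j$ are irreducible and
possibly trivial. We may assume that $D_0$ is the product of the unit
balls of Euclidean or maximum norms on the $W_j$.

\step{First step} Separating the summands.
For $z\in\m Z^r$, let $s^z$ act on $W_j$ as $s^{z_j}$. This map commutes with
$\Ga_\mu$. By \eqref{eqlip}, the function
$z\mapsto\Phi(s^zD)-\Phi(s^zD_0)$ is bounded. We replace $\Phi(D)$ by its
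value under a fixed invariant mean on $\m Z^r$. The three inequalities
remain true, with the same $h$, and now
\begin{equation}
\label{eqscale}
\Phi(s^zD)-\Phi(D)\ \text{ does not depend on $D$.}
\end{equation}
Let $D\subset D'$ be bodies of $W_j$. For a body $E$ in the sum of the other
summands, set $\delta(E)=\Phi(D'\times E)-\Phi(D\times E)$. By
\eqref{eqsuper}, one has $\delta(E)\leq\delta(E')+C$ when $E\subset E'$. By
\eqref{eqscale}, one has $\delta(sE)=\delta(E)$. Hence $\delta$ is constant
up to $O(1)$. It follows that
$$
\Phi(D_1\times\cdots\times D_r)=\Phi^1(D_1)+\cdots+\Phi^r(D_r)+O(1),
$$
where $\Phi^j$ is obtained from $\Phi$ by taking unit balls in the other
factors. Each $\Phi^j$ satisfies \eqref{eqlip}, \eqref{eqsuper} and
\eqref{eqscale}. Letting only one factor vary in \eqref{eqharm}, we get
\begin{equation}
\label{eqharmj}
\sup_D\Big|\int\Phi^j(g^{-1}D)\,d\mu(g)-\Phi^j(D)\Big|<\infty .
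\end{equation}
We now fix $j$. We write $W$ for $W_j$, $d$ for its dimension, $\Psi$ for
$\Phi^j$ and $A$ for the unit ball of $W$, so that $\Psi(A)=0$. By
\eqref{eqharm}, it is enough to prove that, for every $\eps>0$,
\begin{equation}
\label{eqgoal}
\Psi(g^{-1}A)\leq C\eps k+C_\eps
\quad\text{for all $k\geq1$ and $g\in\supp\mu^{*k}$.}
\end{equation}

\step{Second step} The dimension along a subspace.
Call two bodies {\it comparable} if each is contained in the image of the
other by a bounded power of $s$. The values of $\Psi$ on them then differ by
$O(1)$. For a subspace $E\subset W$ and $k\geq0$, set
$$
A_k(E):=A+s^{-k}(A\cap E),\qquad a_k(E):=\Psi(A_k(E)).
$$
The intersection and the sum of $A_{k+l}(E)$ and $s^{-k}A$ are comparable to
$A_k(E)$ and $s^{-k}A_l(E)$. By \eqref{eqsuper} and \eqref{eqscale},
\begin{equation}
\label{eqsubadd}
a_{k+l}(E)\leq a_k(E)+a_l(E)+C .
\end{equation}
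Hence $\alpha(E):=\lim a_k(E)/k=\inf\,(a_k(E)+C)/k$ exists. When $E'$ is
close enough to $E$, depending on $k$, one has $a_k(E')=a_k(E)+O(1)$. Hence
$\alpha$ is upper semicontinuous.

Applying \eqref{eqsuper} to $A_k(E)$ and $A_k(E')$, and \eqref{eqharmj} to
$A_k(E)$, and dividing by $k$, we get
\begin{gather*}
\alpha(E)+\alpha(E')\leq\alpha(E\cap E')+\alpha(E+E'),\\
\alpha(E)=\int\alpha(g^{-1}E)\,d\mu(g).
\end{gather*}
Set $\tau=\alpha(W)/d$. The function $\alpha(E)-\tau\dim E$ attains its
maximum. By the first formula, the sum of two maximizing subspaces is
maximizing, so that there is a largest one. By the second formula, this
largest one is $\Ga_\mu$-invariant. It is therefore $0$ or $W$, where the
function vanishes. This proves that $\alpha(E)\leq\tau\dim E$ for all $E$.

\step{Third step} Proof of \eqref{eqgoal}.
Each $E$ has a neighborhood on which
$a_k+C\leq k(\tau\dim E+\eps)$ for some $k$. By compactness of the
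Grassmannians and \eqref{eqsubadd}, one has, for all $l\geq0$ and all $E$,
$$
a_l(E)\leq l\,(\tau\dim E+\eps)+C_\eps .
$$
Let $g\in\supp\mu^{*k}$. By the Cartan decomposition, $D:=g^{-1}A$ is
comparable to the box spanned by vectors $s^{-t_i}e_i$, where $(e_i)$ is an
orthonormal basis and $t_1\geq\cdots\geq t_d$ are integers. One has
$t_1-t_d=O(k)$ and, since $g$ has determinant one, $\sum t_i=O(1)$. Let
$E_i$ be the span of $e_1,\ldots,e_i$ and $D^i=D\cap s^{-t_i}A$. Applying
\eqref{eqsuper} to $D^i$ and $s^{-t_{i+1}}A$, and using \eqref{eqscale}, we
get
$$
\Psi(D^i)-\Psi(D^{i+1})\leq a_{t_i-t_{i+1}}(E_i)+O(1).
$$
Moreover $\Psi(D)=\Psi(D^1)+O(1)$ and $\Psi(D^d)=\tau d\,t_d+O(1)$. Summing,
$$
\Psi(D)\leq\tau\sum_it_i+\eps\,(t_1-t_d)+C'_\eps .
$$
This is \eqref{eqgoal}. Hence $h=0$ and $\nu$ is invariant.
\end{proof}

\section{An auxiliary random walk}
\label{secschottky}

\bq
In this chapter $\Ga$ is a finitely generated subgroup of noncompact
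semisimple type, and a decomposition \eqref{eqdecomp} is fixed.
\eq

\subsection{Generators of Schottky type}

\bq
We choose generators whose products contract uniformly, by an argument in
the spirit of \cite{AMS}.
\eq

Let $r_i$ be the least rank of a nonzero limit of scalar multiples of
elements of $\Ga$ in ${\rm End}(V_i)$. Since $\Ga$ is unbounded in
${\rm SL}(V_i)$, one has $r_i<\dim V_i$. We use the same letter for a word
$u=a_1\cdots a_n$ and for its product, so that the last letter acts first.

\begin{Lem}
\label{lemschottky}
There exist a finite set $\cA$ generating the group $\Ga$, a constant $C$
and, for each $i$, a compact set $\cU_i$ with nonempty interior in the
Grassmannian of $r_i$-planes of $V_i$, such that:\\
$a)$ for every word $u$ of length $n$ in $\cA$, the set $u\,\cU_i$ is
contained in $\cU_i$ and has diameter at most $C2^{-n}$;\\
$b)$ for every word $u$ and all $w\in\xi\in\cU_i$, one has
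$\|uw\|\geq C^{-1}\|u\|_i\|w\|$;\\
$c)$ for every $w\in V_i$, there is $a\in\cA$ such that $aw$ lies in a plane
of $\cU_i$.
\end{Lem}

\begin{proof}
Let $\Sigma$ be the closure in $\prod{\rm End}(V_i)$ of the set of families
$(c_i\gamma|_{V_i})$, where $\gamma\in\Ga$ and the $c_i$ are scalars. It is
a semigroup. For each $i$, it contains an element with no zero component
whose $i$-th component has rank $r_i$. If $\pi$ and $\pi'$ have no zero
component then, by irreducibility and Lemma \ref{lemzariski}.$a$, the same
holds for $\pi\gamma\pi'$ for some $\gamma\in\Ga$. Hence there is
$\pi\in\Sigma$ whose component $\pi_i$ has rank $r_i$ for all $i$. Let
$\xi_i^0$ be the image of $\pi_i$.

Call $f\in\Ga$ admissible if $\pi f\pi$ has no zero component. By
minimality of $r_i$, the map $\pi_if$ is then injective on $\xi^0_i$. By
Lemma \ref{lemzariski}.$a$, there is a finite set $F$ of admissible elements
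which contains a pair $f$, $f\gamma$ for each $\gamma$ in a generating set
of $\Ga$, and such that $\bigcap_{f\in F}\ker(\pi_if)=0$ for all $i$. We set
$\cA=\gamma_*F$, where $\gamma_*\in\Ga$ is very close to $\pi$ up to scalars.
This set generates $\Ga$.

Fix $i$ and write $r=r_i$. The maps $\wedge^r(\pi_if)$ have rank one and do
not vanish on a small closed ball $O$ around $\xi^0_i$ in
$\m P(\wedge^rV_i)$. Let $O'$ be a concentric ball of much smaller radius,
and $\cU_i$ its intersection with the Grassmannian. If $\gamma_*$ is close
enough to $\pi$, every letter maps $O$ into $O'$ and is $\frac12$-Lipschitz
on $O$. This gives $a)$. For a unit vector $w$, one of the vectors $\pi_ifw$
is bounded away from $0$. The direction of $\gamma_*fw$ is then close to
$\xi^0_i$, which gives $c)$.

Let $\psi$ be a linear form on $\wedge^rV_i$ which does not vanish on $O$.
For a word $u$, the form $\psi\circ u$ does not vanish on $O$ either. Hence,
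up to uniform constants, its modulus on the unit vectors of $O'$ is at
least $\|\psi\circ u\|$. Since $O$ spans $\wedge^rV_i$ and $uO\subset O$,
this norm is comparable to $\|\wedge^ru\|$. By minimality of $r$, the latter
is comparable to $\|u\|_i^r$. Thus the Jacobian of $u$ on a plane of $\cU_i$
is comparable to $\|u\|_i^r$, which gives $b)$.
\end{proof}

We record three consequences. There is $\kappa>1$ such that, for all words
$u$ of length $n$ and $u'$ of any length, all $w\in V_i$ and all
$\xi\in\cU_i$,
\begin{gather}
\label{eqalign}
\dist(uw,u\xi)\leq C2^{-n}\|u\|_i\|w\|,\\
\label{eqgrowth}
\|uu'\|_i\geq C^{-1}\|u\|_i\|u'\|_i,\qquad\|u\|_i\geq C^{-1}\kappa^n .
\end{gather}
For \eqref{eqalign}, write $w$ in a basis whose vectors lie in planes of
$\cU_i$ and use $a)$. The next inequality follows from $a)$ and $b)$. For
the last one, \eqref{eqalign} gives
$1=|\det u|\leq C2^{-n}\|u\|_i^{\dim V_i}$.

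\subsection{Limit subalgebras}

\bq
Each infinite word defines a nilpotent group which acts on $X$.
\eq

Let $B$ be the space of sequences $b=(b_1,b_2,\ldots)$ in $\cA$, with the
uniform Bernoulli measure $\beta$ and the shift $T$. We write $ub$ for the
concatenation of a word $u$ and of $b$. Let $\xi_i(b)$ be the unique plane
in $\bigcap_nb_1\cdots b_n\,\cU_i$, and $\xi(b):=\bigoplus_i\xi_i(b)$. The map
$\xi$ is continuous and $\xi(b)=b_1\xi(Tb)$. For $u=b_1\cdots b_n$ and
$w\in\xi_i(b)$, Lemma \ref{lemschottky}.$b$ gives
\begin{equation}
\label{eqcontract}
\|u^{-1}w\|\leq C\|u\|_i^{-1}\|w\|\leq C'\kappa^{-n}\|w\| .
\end{equation}

\begin{Lem}
\label{lemxi}
$a)$ For all $b$, the space $\xi(b)$ is a nilpotent subalgebra.\\
$b)$ If $v\notin\g c$, then $v\notin\g c\oplus\xi(b)$ for $\beta$-almost
all $b$.
\end{Lem}

\begin{proof}
$a)$ Let $v=[w,w']$ with $w\in\xi_i(b)$ and $w'\in\xi_j(b)$, and let
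$u=b_1\cdots b_n$. By \eqref{eqcontract}, one has
$\|u^{-1}v\|=O(\|u\|_i^{-1}\|u\|_j^{-1})$. In particular $v_{\g c}=0$. If
$v_k\neq0$, then $V_k$ is a quotient of $V_i\otimes V_j$, so that
$\|u\|_k=O(\|u\|_i\|u\|_j)$. Now \eqref{eqalign}, applied to $u^{-1}v_k$,
gives $\dist(v_k,\xi_k(b))=O(2^{-n})$. Hence $v\in\xi(b)$. A bracket of $l$
elements of $\xi(b)$ is contracted by $u^{-1}$ at the rate $\kappa^{-ln}$.
For $l$ large this is only possible for the zero vector.

$b)$ For a nonzero subspace $E\subset V_i$, let $q(E)$ be the probability
that $E\subset\xi_i(b)$. We must show that $q=0$. If not, consider the
subspaces of maximal dimension with $q(E)>0$. The corresponding events are
almost disjoint, so that among them $q$ attains its maximum on a finite
set. Since $q(E)$ is the average of the $q(a^{-1}E)$, $a\in\cA$, this finite
set is $\Ga$-invariant. This contradicts strong irreducibility.
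\end{proof}

Let $N_b$ be the space $\xi(b)$ with the Baker--Campbell--Hausdorff product.
Following \cite[Lem. 4.1]{BQ21}, we define a continuous morphism
$$
e_b:N_b\to G,\qquad e_b(w)=u\exp(u^{-1}w)u^{-1},
\quad\text{$u=b_1\cdots b_n$, $n$ large.}
$$
By \eqref{eqlocal} and \eqref{eqcontract}, this does not depend on $n$, and
there is $\eps_0>0$, independent of $b$, such that $e_b(w)=\exp w$ for
$\|w\|\leq\eps_0$. Thus $N_b$ acts on $X$ with discrete stabilizers. One
has $e_{ub}(uw)=u\,e_b(w)u^{-1}$ for every word $u$.

\section{New directions of invariance}
\label{secdrift}

\bq
In this chapter $\Ga$ is still finitely generated and of noncompact
semisimple type. We let $\nu$ be a $\Ga$-invariant ergodic probability
measure on $X$, with stabilizer $L$, and we assume that {\it $\nu$ gives no
mass to the $L$-orbits}. This will lead to a contradiction.
\eq

The Lie algebra $\g l$ is $\Ga$-invariant. We choose an invariant complement
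$\g r$, and a decomposition \eqref{eqdecomp} in which each $V_i$ lies in
$\g l$ or in $\g r$. We keep the notation of Chapter \ref{secschottky}. The
map $T(b,x):=(Tb,b_1^{-1}x)$ preserves $\beta\otimes\nu$. Since $\cA$
generates $\Ga$, it is ergodic, by Kakutani's random ergodic theorem.

Let $m(b,x)$ be the leafwise measure of $\nu$ at $x$ for the action of $N_b$.
We view it as a Radon measure on $\g g$ carried by $\xi(b)$, normalized by
the integral of a fixed bump function around $0$. By naturality, on a
conull set and for all words $u$,
\begin{equation}
\label{eqequiv}
m(ub,ux)\ \text{ is proportional to }\ u_*m(b,x).
\end{equation}
The $w\in N_b$ such that $m(b,x)\cdot w$ is proportional to $m(b,x)$ form a
closed subgroup $W(b,x)$. Its Lie algebra $\g w(b,x)\subset\xi(b)$ satisfies
$\g w(ub,ux)=u\,\g w(b,x)$.

\begin{Lem}
\label{lemexact}
Almost surely, $m(b,x)\cdot w=m(b,x)$ for all $w\in\g w(b,x)$.
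\end{Lem}

\begin{proof}
Let $R(b,x)>0$ be the supremum of the $R$ such that every $w\in\g w(b,x)$
with $\|w\|\leq R$ multiplies $m(b,x)$ by a scalar in $[\frac12,2]$. By
\eqref{eqcontract} and \eqref{eqequiv}, one has
$R\geq C^{-1}\kappa^nR\circ T^n$. Since $T$ preserves the measure,
$R=\infty$ almost surely. The scalar is then a bounded positive character
of the subgroup $\g w(b,x)$ of $N_b$, hence it is trivial.
\end{proof}

\subsection{Transverse pairs of points}

\bq
We find close points whose displacement lies in $\g r$. The argument is
adapted from \cite{Ei}.
\eq

\begin{Lem}
\label{lempairs}
Every set $X_1\subset X$ of positive measure contains pairs of points $x$,
$\exp(v)x$ with $v\in\g r\smallsetminus\g c$ arbitrarily small.
\end{Lem}

\begin{proof}
Let $\mu_\cA$ be the uniform measure on $\cA$. By the ergodic theorem, we
may assume that $\frac1n\sum_{k<n}\mu_\cA^{*k}*\delta_x\to\nu$ for all
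$x\in X_1$.

Let $L_0$ be a small ball around $e$ in $L$, with its Haar measure. Let $X_2$
be the set of $x$ such that $\ell x\in X_1$ for more than $9/10$ of the
$\ell\in L_0$. Since $L$ acts continuously on ${\rm L}^1(\nu)$, one has
$\nu(X_2)>0$ if $L_0$ is small. As $L$-orbits are negligible, there are
$x\in X_2$ and $g_k\to e$ with $g_kx\in X_2$ and $g_k\notin L$.

By the implicit function theorem, for $\ell\in L_0$ there is a unique
$\ell'$ near $e$ in $L$ such that $\ell'g_k\ell^{-1}=\exp v$ with $v\in\g r$
small. As $k\to\infty$, the vector $v$ tends to $0$, and the analytic map
$\ell\mapsto\ell'$ tends to the identity with Jacobian tending to $1$. Hence,
for $k$ large, we can choose $\ell$ such that $\ell x$ and
$\ell'g_kx=\exp(v)\ell x$ are both in $X_1$.

One has $\exp v\notin L$. If $v$ were in $\g c$, then $\exp v$ would commute
with $\cA$ by \eqref{eqlocal}. Comparing the averages from our two points,
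we would get $\exp(v)_*\nu=\nu$, a contradiction.
\end{proof}

\subsection{The drift}

\bq
We move a transverse pair apart, while keeping the distortion along
$\xi(b)$ bounded.
\eq

\begin{Prop}
\label{prodrift}
Almost surely, $\g w(b,x)\cap\g r\neq0$.
\end{Prop}

\begin{proof}
If not, by ergodicity, this intersection is almost surely zero. Then $0$ is
almost surely an isolated point of $W(b,x)\cap\g r$.

\step{First step} A weighted martingale.
For $i\in I$, let $r_i\theta^i(b)$ be the logarithm of the Jacobian of
$b_1:\xi_i(Tb)\to\xi_i(b)$. This defines $\theta:B\to\m R^I$. By Lemma
\ref{lemschottky}.$b$, its Birkhoff sums satisfy
\begin{equation}
\label{eqtheta}
\theta_n^i(b)=\log\|b_1\cdots b_n\|_i+O(1).
\end{equation}
Let $\rho(z)$ be the probability density on $\m R^I$ proportional to
$e^{-\|z\|}$. We give $\Om:=B\times\m R^I\times X$ the probability measure
$\m P=\beta\otimes\rho(z)dz\otimes\nu$. Let $\mathcal Q_n$ be the
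$\sigma$-algebra generated by the $n$-th iterate of the map
$$
(b,z,x)\mapsto(Tb,\;z-\theta(b),\;b_1^{-1}x).
$$
These $\sigma$-algebras decrease. With $u=b_1\cdots b_n$, the atom of
$\omega=(b,z,x)$ in $\mathcal Q_n$ consists of the points
$$
\omega_a=(aT^nb,\;z_a,\;au^{-1}x),\qquad
z_a=z-\theta_n(b)+\theta_n(aT^nb),
$$
where $a$ runs over the words of length $n$. Since $\nu$ is $\Ga$-invariant,
replacing one initial word by another preserves
$\beta\otimes dz\otimes\nu$. Hence the conditional probability of $\omega_a$
is proportional to $\rho(z_a)$. It does not depend on $x$.

By \eqref{eqtheta}, changing the last letter of $a$ moves $z_a$ by a bounded
amount, and so changes $\rho(z_a)$ by a bounded factor. Therefore there is
$c_0>0$ such that, in every atom of every $\mathcal Q_n$, $n\geq1$,
\begin{equation}
\label{eqlast}
\text{each letter ends the word $a$ with probability at least $c_0$.}
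\end{equation}

By Lusin's theorem, we choose $0<\eps\leq\eps_0$ and a compact set
$K\subset\Om$ with $\m P(K)>1-c_0/8$ such that, on $K$, the map $m$ is
continuous, properties (L1) and \eqref{eqequiv} hold, and
\begin{equation}
\label{eqisolated}
W(b,x)\ \text{ contains no $w\in\g r$ with $0<\|w\|\leq\eps$.}
\end{equation}
Let $K'\subset K$ be the set of points at which the conditional probability
of $\Om\smallsetminus K$ given $\mathcal Q_n$ is less than $c_0/2$ for all
$n\geq0$. By Doob's maximal inequality, $\m P(K')\geq3/4$.

\step{Second step} Choosing the points and the word.
The set $X_1$ of points $x$ over which the fiber of $K'$ has measure
greater than $1/2$ is not negligible. Take $x$ and $y=\exp(v)x$ in $X_1$ as
in Lemma \ref{lempairs}. By Lemma \ref{lemxi}.$b$, there is $(b,z)$ such
that
$$
\omega=(b,z,x)\in K',\qquad\omega'=(b,z,y)\in K',\qquad
v\notin\g c\oplus\xi(b).
$$
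We write $\lesssim$ and $\asymp$ for estimates whose constants depend only
on $\cA$ and $K$. Set $u_n=b_1\cdots b_n$ and
$$
\Delta_n:=\max_i\|u_n\|_i\,\|u_n^{-1}v_i\| .
$$
One has $\Delta_0\leq\|v\|$ and $\Delta_{n+1}\lesssim\Delta_n$. By
\eqref{eqalign}, one has $\dist(v_i,\xi_i(b))\lesssim2^{-n}\Delta_n$ for all
$i$, so that $\Delta_n$ is unbounded. Fix a small $\eta>0$, assume
$\|v\|<\eta$, and let $n$ be the first integer with $\Delta_n\geq\eta$. Then
$\Delta_n\asymp\eta$, and $n\to\infty$ when $v\to0$.

Let $i$ realize the maximum in $\Delta_n$. By Lemma \ref{lemschottky}.$c$,
some letter sends $u_n^{-1}v_i$ into a plane of $\cU_i$. By \eqref{eqlast}
and the definition of $K'$, there is a word $a$ of length $n$ which ends
with this letter and such that $\omega_a$ and $\omega'_a$ are both in $K$.
Since $z$ and $z_a$ are bounded, \eqref{eqtheta} gives
\begin{equation}
\label{eqsync}
\|a\|_j\asymp\|u_n\|_j\quad\text{for all $j\in I$.}
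\end{equation}
Set $v':=au_n^{-1}v\in\g r$. By \eqref{eqsync}, Lemma \ref{lemschottky}.$b$
and \eqref{eqalign},
\begin{equation}
\label{eqvprime}
\|v'\|\asymp\eta,\qquad
\dist\big(v',\xi(aT^nb)\big)\lesssim\|v\|+2^{-n}.
\end{equation}
All the intermediate vectors have norm $\lesssim\eta$. This is clear for
$u_k^{-1}v$, $k\leq n$. For $a'u_n^{-1}v$, where $a'$ is a final segment of
$a$, it follows from \eqref{eqgrowth} and \eqref{eqsync}. If $\eta$ is small
enough in terms of $\cA$, $K$ and $\eps$, we may thus apply \eqref{eqlocal}
letter by letter, and we get
$$
au_n^{-1}y=\exp(v')\,au_n^{-1}x,\qquad\|v'\|\leq\eps .
$$

\step{Third step} Passing to the limit.
We keep $\eta$ fixed and let $v\to0$. Along a subsequence, $\omega$ and
$\omega'$ tend to the same point $(b^0,z^0,x^0)$ of $K$, while $\omega_a$ and
$\omega'_a$ tend to points $(b^1,z^1,x^1)$ and $(b^1,z^1,\exp(w)x^1)$ of $K$.
By \eqref{eqvprime}, one has $w\in\g r\cap\xi(b^1)$ and $0<\|w\|\leq\eps$.

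By \eqref{eqsync} and Lemma \ref{lemschottky}.$b$, the maps
$au_n^{-1}:\xi(b)\to\xi(aT^nb)$ and their inverses are bounded. We may assume
that they tend to an isomorphism $M:\xi(b^0)\to\xi(b^1)$. By
\eqref{eqequiv} and the continuity of $m$ on $K$, the measures $m(b^1,x^1)$
and $m(b^1,\exp(w)x^1)$ are both proportional to $M_*m(b^0,x^0)$. By (L1),
$w$ belongs to $W(b^1,x^1)$. This contradicts \eqref{eqisolated}.
\end{proof}

\subsection{Removing the dependence on the point}

\bq
We show that part of $\g w(b,x)\cap\g r$ does not depend on $x$.
\eq

\begin{Prop}
\label{proconstant}
There is a subspace $\g v\subset\g r$ such that, almost surely,
$0\neq\g v\cap\xi(b)\subset\g w(b,x)$.
\end{Prop}

\begin{proof}
For $J\subset I$, set $V_J=\bigoplus_{i\in J}V_i$. By ergodicity, the
dimension of $\g w(b,x)\cap V_J$ is almost surely constant. By Proposition
\ref{prodrift}, we can choose $J$ minimal such that $V_J\subset\g r$ and
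this dimension is not zero. We set
$$
E(b,x):=\g w(b,x)\cap V_J .
$$
By minimality, $V_J$ lies in a single $\g g_p$, and $E(b,x)$ almost surely
projects injectively into each $V_i$, $i\in J$.

\step{First step} We claim that, for all $k\geq1$ and almost all
$(x,b^0,\ldots,b^k)$,
\begin{equation}
\label{eqholonomy}
\big(E(b^0,x)+\cdots+E(b^k,x)\big)\cap\xi(b^0)=E(b^0,x).
\end{equation}
Let $K\subset B\times X$ be a compact set of measure at least $1-\delta$ on
which $E$ is continuous and has the above injectivity property. For a
uniform random word $u$ of length $n$, each point $(ub^j,ux)$ has law
$\beta\otimes\nu$. Hence, for $(x,b^0,\ldots,b^k)$ outside a set of measure
$(k+1)\delta$, there are arbitrarily long words $u$ such that
$(ub^j,ux)\in K$ for all $j$. Along a sequence of such words, these $k+1$
points tend to the same point of $K$. Hence the spaces $uE(b^j,x)$ tend to
the same space $E_\infty$, which projects injectively into each $V_i$,
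$i\in J$.

We may assume that scalar multiples of $u|_{V_J}$ tend to a nonzero map
$q=(q_i)_{i\in J}$. By Lemma \ref{lemschottky}.$b$, a nonzero component $q_i$
is injective on every plane of $\cU_i$. Since there is at least one such
component, $q$ is injective on $E(b^j,x)$, and $qE(b^j,x)=E_\infty$ for all
$j$. By the property of $E_\infty$, all the $q_i$ are then nonzero, so that
$q$ is injective on $\xi(b^0)\cap V_J$. Thus $q$ maps the left side of
\eqref{eqholonomy} injectively into $E_\infty$. Comparing dimensions and
letting $\delta\to0$, we get the claim.

\step{Second step}
Let $\g v(x)$ be the smallest subspace which contains $E(b,x)$ for
$\beta$-almost all $b$. It is almost surely the sum of the spaces $E(b^j,x)$
for an independent sequence $(b^j)$. By \eqref{eqholonomy},
$$
\g v(x)\cap\xi(b)=E(b,x)\quad\text{almost surely.}
$$
For $a\in\cA$, the equality $aE(b,x)=E(ab,ax)$ gives
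$a\g v(x)\subset\g v(ax)$. Since $a$ preserves $\nu$, the two dimensions
have the same mean, and this inclusion is almost surely an equality. The
law of $\g v(x)$ is therefore $\Ga$-invariant. By Lemma
\ref{lemzariski}.$b$, the space $\g v(x)$ is itself $\Ga$-invariant. Hence
$\g v(ax)=\g v(x)$, and $\g v(x)$ is constant by ergodicity.
\end{proof}

\section{Homogeneous measures and orbit closures}
\label{sechom}

\bq
We can now prove the statements of the introduction.
\eq

\subsection{Classification of measures}

\begin{Thm}
\label{thinv}
Let $G$ be an $S$-adic Lie group, $\La$ a discrete subgroup, and $\Ga$ a
closed compactly generated subgroup of noncompact semisimple type. Every
$\Ga$-invariant ergodic probability measure $\nu$ on $G/\La$ is homogeneous.
\end{Thm}

\begin{proof}
Finitely many elements of $\Ga$ close to $e$ span a subgroup whose closure
has the same Lie algebra as $\Ga$, and is thus open in $\Ga$. Since $\Ga$ is
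compactly generated, it has a dense finitely generated subgroup. This
subgroup is of the same type and $\nu$ is ergodic for it. We replace $\Ga$
by this subgroup.

Let $L$ be the stabilizer of $\nu$. If an $L$-orbit has positive mass, it has
full mass by ergodicity, and $\nu$ is homogeneous. Otherwise Chapter
\ref{secdrift} applies. By Proposition \ref{proconstant} and Lemma
\ref{lemexact}, there are $b\in B$ and a line
$\m Q_pw\subset\g r\cap\xi(b)$ under which $m(b,x)$ is right invariant for
$\nu$-almost all $x$. By Lemma \ref{lemright}, the group $e_b(\m Q_pw)$
preserves $\nu$. Hence $w\in\g l\cap\g r=0$, a contradiction.
\end{proof}

\begin{Thm}
\label{thstat}
Let $G$ be an $S$-adic Lie group, $\La$ a discrete subgroup, and $\mu$ a
compactly supported probability measure on $G$ with $\Ga_\mu$ of noncompact
semisimple type. Every $\mu$-ergodic $\mu$-stationary probability measure on
$G/\La$ is $\Ga_\mu$-invariant and homogeneous.
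\end{Thm}

\begin{proof}
The measure is $\Ga_\mu$-invariant by Proposition \ref{proinv}, and it is
$\Ga_\mu$-ergodic by extremality. Since $\Ga_\mu$ is compactly generated,
Theorem \ref{thinv} applies.
\end{proof}

\subsection{Compact orbit closures}

\bq
We pass from measures to orbits with a Margulis function, as in
\cite{EsMa} and \cite{BQIII}.
\eq

\begin{Thm}
\label{thorbit}
Let $G$, $\La$ and $\mu$ be as in Theorem \ref{thstat}, and let $x\in G/\La$
be such that $\overline{\Ga_\mu x}$ is compact. Then $\overline{\Ga_\mu x}$ is
the support of a $\Ga_\mu$-invariant homogeneous probability measure, and
$\frac1n\sum_{k<n}\mu^{*k}*\delta_x$ converges to this measure.
\end{Thm}

\begin{Rmq}
A lattice $\La$ in a $p$-adic Lie group $G$ is cocompact. Indeed a torsion
free compact open subgroup acts freely on $G/\La$, with open orbits of equal
volume. In this case Theorem \ref{thorbit} applies to every point.
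\end{Rmq}

\begin{proof}
Write $\bar v=v-v_{\g c}$. By Furstenberg's theorem (see
\cite[Ch. 4]{BQbook} for local fields), on each $V_i$ the sequence
$\frac1n\int\log(\|gv\|/\|v\|)\,d\mu^{*n}(g)$ tends to a positive limit,
uniformly in $v\neq0$. Expanding in $\delta$, we find $N\geq1$ and $\delta>0$
such that, for all $v\notin\g c$,
\begin{equation}
\label{eqmargulis}
\int\|g\bar v\|^{-\delta}\,d\mu^{*N}(g)\leq\tfrac12\|\bar v\|^{-\delta}.
\end{equation}
Let $Q$ be the union of the supports of the $\mu^{*k}$, $0\leq k\leq N$, and
of their inverses. Let $M$ bound the norms of $\Ad(Q)$.

Let $\cY$ be the set of compact supports of $\mu$-ergodic stationary
probability measures. By Theorem \ref{thstat}, each $Y\in\cY$ is an orbit of
a closed subgroup containing $\Ga_\mu$. Let $\g r$ be an invariant complement
to the Lie algebra of this subgroup. For $\eps$ small, the map
$(v,y)\mapsto\exp(v)y$ is an open embedding of
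$\{v\in\g r:\|v\|<M\eps\}\times Y$, and \eqref{eqlocal} holds for these $v$
and for $g\in Q$. We set
\begin{align*}
O_Y&:=\{\exp(v)y: v\in\g r,\ \|v\|<\eps,\ y\in Y\},\\
Y^+&:=\{\exp(v)y: v\in\g r\cap\g c,\ \|v\|<\eps,\ y\in Y\}.
\end{align*}
The set $Y^+$ is a union of translates of $Y$ by elements which commute with
$\Ga_\mu$. These translates belong to $\cY$ and have the dimension of $Y$.
Let $\nu$ be a limit point of the averages in the statement. It is a
stationary probability measure with compact support.

\step{First step} If $\nu(Y^+)>0$, then $x\in Y^+$.
Set $f(\exp(v)y)=\|\bar v\|^{-\delta}$ on $O_Y$ and $f=0$ elsewhere. If
$g\in Q$ and $f(gx')>(M/\eps)^\delta$, then $x'=\exp(v)y$ lies in $O_Y$ and
$f(gx')=\|g\bar v\|^{-\delta}$. By \eqref{eqmargulis}, for all $x'$,
$$
\int f(gx')\,d\mu^{*N}(g)\leq\tfrac12f(x')+(M/\eps)^\delta .
$$
If $x\notin Y^+$, then $f$ is bounded on $Qx$, and the integrals of $f$
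against $\mu^{*n}*\delta_x$ are bounded. The open neighborhood $\{f>t\}$ of
$Y^+$ then has $\nu$-measure $O(1/t)$, so that $\nu(Y^+)=0$.

\step{Second step} Countability.
Suppose that $Y'\in\cY$ is contained in $O_Y$, and let $\exp(v)y\in Y'$. Since
$Y'$ is invariant, an induction shows that $\|gv\|<\eps$ for every product
$g$ of elements of $\supp\mu$. By \eqref{eqmargulis}, this forces
$\bar v=0$. Hence $Y'\subset Y^+$. Now the space of compact subsets of $X$ is
second countable, and the condition $Y'\subset O_Y$ is open. By Lindel\"of's
theorem, for each $d$, the members of $\cY$ of dimension $d$ are covered by
countably many sets $Y^+$ with $\dim Y=d$.

\step{Third step} Conclusion.
Let $d$ be the least integer such that a positive proportion of the ergodic
components of $\nu$ have a support of dimension $d$. By the first two steps,
$x$ lies in some $Y\in\cY$ of dimension $d$. Let $\nu_Y$ be an ergodic
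stationary measure with support $Y$. The measure $\nu$ is carried by $Y$, so
almost all its components are homogeneous measures of dimension at least
$d$ carried by $Y$. They are therefore absolutely continuous with respect to
$\nu_Y$, and equal to $\nu_Y$ by ergodicity. Hence $\nu=\nu_Y$ and
$Y=\overline{\Ga_\mu x}$. The same argument shows that $\nu_Y$ is determined
by $Y$, so that the limit point is unique.
\end{proof}

\subsection{Piecewise affine groups and one-parameter subgroups}
\label{secexample}

\bq
We end with a family of groups to which the theorems above apply, and in
which Ratner's theorems fail.
\eq

Say that a homeomorphism $f$ of $\m Z_p^d$ has {\it constant derivative}
$A\in{\rm GL}(d,\m Q_p)$ if $f(x+v)=f(x)+Av$ for all $x$ and all $v$ in a
neighborhood of $0$. Let $K\simeq\m Z_p^d$ be the group of translations
$\tau_v$. Let $G$ be spanned by $K$ and by countably many maps with constant
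derivative. Since $f\tau_vf^{-1}=\tau_{Av}$ for small $v$, the group $G$ has a
topology for which $K$ is an open subgroup. It is a $p$-adic Lie group with
abelian Lie algebra $\m Q_p^d$, and $\Ad(f)=A$. As $K$ is simply transitive
on $\m Z_p^d$, the stabilizer $\La$ of $0$ is a cocompact lattice and
$G/\La=\m Z_p^d$.

\begin{Cor}
\label{coraffine}
Let $\Ga$ be a finitely generated group of homeomorphisms of $\m Z_p^d$ with
constant derivatives. If these derivatives form an unbounded Zariski dense
subgroup of ${\rm SL}(d,\m Q_p)$, then every $\Ga$-orbit is finite or has
open closure.
\end{Cor}

\begin{proof}
By Theorem \ref{thorbit}, an orbit closure is an orbit of a closed subgroup
whose Lie algebra is $\Ga$-invariant, hence equal to $0$ or to $\m Q_p^d$.
\end{proof}

For $x\in\m Z_p$, let $x_0\in\{0,\ldots,p-1\}$ be its residue modulo $p$.
Consider the baker's map of $\m Z_p^3$,
$$
\sigma(x,y,z):=\Big(\frac{x-x_0}p,\ \frac{y-y_0}p,\ x_0+py_0+p^2z\Big).
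$$
It is a homeomorphism with constant derivative
${\rm diag}(p^{-1},p^{-1},p^2)$. Corollary \ref{coraffine} applies for
instance to the group spanned by $\sigma$ and ${\rm SL}(3,\m Z)$.

\begin{Thm}
\label{thratner}
Let $G$ be the compactly generated $p$-adic Lie group spanned by $\sigma$ and
the translations of $\m Z_p^3=G/\La$. There is a one-parameter subgroup
$U\simeq\m Q_p$ of $G$ which acts minimally and uniquely ergodically on the
compact set
$$
Y=\m Z_p\times\{0\}\times
\Big\{\sum_{j\geq0}c_jp^{2j}: c_j\in\{0,\ldots,p-1\}\Big\}.
$$
This set, of Hausdorff dimension $3/2$, is not an orbit of a closed subgroup
of $G$. In particular its $U$-ergodic probability measure is not homogeneous.
\end{Thm}

\begin{proof}
One has $\sigma\tau_{(pt,0,0)}\sigma^{-1}=\tau_{(t,0,0)}$ for $t\in\m Z_p$.
Hence the formula
$$
u(p^{-k}t):=\sigma^k\tau_{(t,0,0)}\sigma^{-k},\qquad t\in\m Z_p,\ k\geq0,
$$
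defines an injective continuous morphism $u:\m Q_p\to G$. Let $U$ be its
image.

The map $\sigma^k$ is a bijection of $Y$. It removes the first $k$ digits of
$x$, and inserts them as $c_{k-1},\ldots,c_0$ in front of the former digits
$c_j$. Hence the orbits of the compact group $u(p^{-k}\m Z_p)$ in $Y$ are the
sets on which the $c_j$, $j\geq k$, are fixed. For the Haar measure on such
an orbit, the variables $x,c_0,\ldots,c_{k-1}$ are independent and uniform.
Letting $k\to\infty$, we see that all the $U$-orbits in $Y$ are dense, and
that the only invariant probability measure is the one for which $x$ and
all the $c_j$ are independent and uniform.

Suppose that $Y$ is an orbit of a closed subgroup $L$. It is then a countable
union of orbits of $L\cap K$. By Baire's theorem, one of them has nonempty
interior in $Y$. Its third projection is a coset of a closed subgroup of
$\m Z_p$, hence a point or an open set. But the third factor of $Y$ has no
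isolated point and has empty interior in $\m Z_p$. This is a contradiction.
\end{proof}

\begin{Rmq}
The group $\Ad(U)$ is trivial. Thus Theorem \ref{thratner} also shows that
compact generation cannot be dropped from Theorem \ref{thinv}.
\end{Rmq}

\end{document}
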